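# Isoparametric hypersurfaces in compact symmetric spaces, and their classification in $S^n\times S^m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isoparametric hypersurfaces of $S^n\times S^m$, for all dimensions and radii and without assuming completeness. This finishes the classification of isoparametric submanifolds in products of two space forms. We first extend Münzner's algebraicity theorem to every simply connected symmetric space of compact type. As a consequence, each such space has only finitely many isotopy classes of closed isoparametric hypersurfaces.

## 1. Results

A hypersurface is *isoparametric* if its nearby local parallel hypersurfaces have constant mean curvature. Our hypersurfaces are connected but need not be complete.

**Previous work.** Chen, Liu and Yang [CLY] classified isoparametric submanifolds of products of two space forms, except hypersurfaces in $\mathbb H^n\times\mathbb H^m$ and $S^n\times S^m$. The hyperbolic case was settled by Gao–Ma–Yao [GMY] and Li–Tan–Yao [LTY].

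For spheres, Urbano [U] settled $S^2\times S^2$. De Lima and Pipoli [dLP] proved that the angle function is constant and obtained a classification under extra hypotheses. T. Wang [TW] showed that nontrivial isoparametric foliations of $S^n\times S^n$ come from polynomials of bidegree $(g,g)$, and treated $g=1,2$. Unequal dimensions and the degrees $g=3,4,6$ remained open.

In general compact symmetric spaces, the theory of *closed* isoparametric hypersurfaces is due to Terng–Thorbergsson [TT] and Heintze–Liu–Olmos [HLO], the latter relating them to eigenfunctions. Ge, Qian and Tang [GQT] proved finiteness of diffeomorphism types in rank one and for curvature-adapted hypersurfaces.

**New results.** Write points of spheres as unit vectors, and let $\pi:S^{2m-1}\to S^m$, $m=2,4,8$, be the Hopf maps.

**Theorem 1.** *Let $n\ge m\ge2$, and give $S^n\times S^m$ a product of round metrics of any radii. A hypersurface is isoparametric if and only if, up to $O(n+1)\times O(m+1)$, it is an open part of one of the following.*

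* **(a)** *$L'\times S^m$ or $S^n\times L'$, with $L'$ isoparametric.*
* **(b)** *For $n=m$, a regular level of $\langle x,y\rangle$ or of $\sum_{i=1}^k\langle E_ix,y\rangle^2$, where $2\le k\le n-1$ and $E_i^TE_j+E_j^TE_i=2\delta_{ij}I$.*
* **(c)** *For $(n,m)=(3,2),(7,4),(15,8)$, a regular level of $\langle\pi(x),y\rangle$.*
* **(d)** *For $n=m=15$, a regular level of $\langle\pi(x),\pi(y)\rangle$.*
* **(e)** *For $n=m=7$, the set $\{(x,y):xy\in L'\}$, where $xy$ is the octonion product and $L'\subset S^7$ is isoparametric with $3$, $4$ or $6$ principal curvatures.*

The Clifford examples in (b) are due to Cui and Wang (see [TW]). Family (d) has bidegree $(2,2)$ but is absent from the list in [TW], so we treat that degree afresh.

Now let $M=G/K$ be a simply connected symmetric space of compact type. Fix a maximal abelian subspace $\mathfrak a\cong\mathfrak a^*$ and positive restricted roots $\alpha$, with multiplicities $d_\alpha$. Write $L^2(M)=\bigoplus V_\lambda$, summed over the dominant spherical weights.

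**Theorem 2.** *Let $L\subset M$ be an isoparametric hypersurface. There are a weight $\lambda\ne0$, integers $m_\pm\ge1$ and a real function $f\in\mathbb R\oplus V_\lambda$ such that $L$ is an open part of a regular level of $f$ and, with $\mu=|\lambda|$,*
$$|\nabla f|^2=\mu^2(1-f^2),\qquad \Delta f=-\tfrac{\mu^2}{2}\big((m_++m_-+2)f+m_+-m_-\big).\tag{1}$$
*Every unit normal of every regular level is $G$-conjugate to $\lambda/\mu$, and*
$$(m_++m_-)\,\lambda=2\sum_{\langle\alpha,\lambda\rangle>0}d_\alpha\,\alpha.\tag{2}$$

**Corollary 3.** *$M$ contains only finitely many closed isoparametric hypersurfaces up to ambient isotopy.*

**Input from spheres.** Theorem 1 uses the classification in a single sphere; see [Ch, FKM].

A *Clifford system* is a family of symmetric matrices $P_0,\dots,P_k$ on $\mathbb R^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$. If $l=k\ge2$, then $k\in\{2,4,8\}$ and its quadratic forms are the components of a Hopf map.

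A *Cartan–Münzner (CM) polynomial* is a form of degree $g$ on $\mathbb R^{n+1}$ satisfying (1) on the unit sphere with $\mu=g$. For $g=2$ it is the quadratic form of a symmetric involution. For $g\ge3$, up to sign and orthogonal maps, it is either an FKM quartic
$$|z|^4-2\sum_{i=0}^k\langle P_iz,z\rangle^2,\qquad l\ge\max(2k,k+2),\quad (m_+,m_-)=(k,l-k-1),$$
or one of the homogeneous examples below. Here $H$ is the identity component of the symmetry group, up to covering.

| $g$ | $n$ | $H$ |
|---|---|---|
| 3 | $4,\ 7,\ 13,\ 25$ | $SO(3),\ SU(3),\ Sp(3),\ F_4$ |
| 4 | $9,\ 19,\ 31$ | $Sp(2),\ U(5),\ Spin(10)U(1)$ |
| 6 | $7,\ 13$ | $SO(4),\ G_2$ |

The quartics in the table have multiplicities $\{2,2\}$, $\{4,5\}$ and $\{9,6\}$. The last is also given by the FKM formula, with $(k,l)=(9,16)$. On $S^7$ there is a single quartic family, with $k=1$ and $H=SO(2)SO(4)$. The sextic on $S^7$ is the Hopf pullback of the cubic on $S^4$ [Mi].

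## 2. Proof of Theorem 2

Steps 1 and 2 adapt two ideas of Münzner: symmetry at a focal submanifold, and iterating the Laplacian on a sum of squares.

**Step 1: the local equations.** At $p\in L$ let $N$ be a unit normal, $A$ the shape operator, and $B$ the nonnegative square root of $R(\cdot,N)N$ on $T_pL$. The Jacobian of $p\mapsto\exp_p(tN)$ is
$$D(t)=\det\big(\cos tB-B^{-1}\sin(tB)A\big)=\det(B^{-1}\sin tB)\,\det(B\cot tB-A),$$
with the obvious limits on $\ker B$. It is entire of exponential type, and it is locally independent of $p$ because $L$ is isoparametric.

For nonreal $t$, the imaginary part of $B\cot tB$ is definite, so all zeros of $D$ are real. For $s>0$ the same formulas give
$$\det\cosh sB\le|D(is)|\le C(1+s)^{\dim L}e^{s\operatorname{tr}B}.\tag{3}$$
We have $B\neq0$ since the Ricci curvature is positive. So $D$ is not a polynomial times $e^{at}$ with $a$ real. By Hadamard's theorem it has infinitely many zeros.

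Let $t_0$ be a zero. On some open subset of $L$, the map $\exp(t_0N)$ has constant corank $k\ge1$, with image a submanifold $V$. The velocities of the normal geodesics at time $t_0$ fill an open subset of the unit normal bundle of $V$.

For $\xi$ in this subset, $s^k\det(d\exp^\perp)_{s\xi}=c\,D(t_0+s)$, because both sides are determinants of the same space of Jacobi fields. The leading term at $s=0$ shows that $c$ is independent of $\xi$. The left side is analytic on each normal sphere $S^k$, which is connected, so the identity also holds at $-\xi$. Hence $D(t_0-s)=\pm D(t_0+s)$.

The zeros therefore form an arithmetic progression with alternating multiplicities $m_\pm$. Hadamard's theorem and this symmetry give
$$D(t_0+s)=c'\sin^{m_+}(\mu s/2)\cos^{m_-}(\mu s/2)$$
for some $\mu>0$. By (3),
$$\operatorname{tr}B=\mu(m_++m_-)/2.\tag{4}$$
The signed distance $t$ from $L$ satisfies $\Delta t=D'(t)/D(t)$. Thus $f=\cos\mu(t-t_0)$ satisfies (1) near $p$.

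**Step 2: extension.** For a suitable constant $c_0$, the function $u=f-c_0$ satisfies $\Delta u=-\kappa u$ with $\kappa>0$. In particular it is analytic. Let $X_i$ be the Killing fields of an orthonormal basis of $\mathfrak g$, and put
$$\Phi_k=\sum(X_{i_1}\cdots X_{i_k}u)^2.$$
Killing fields commute with $\Delta$, so $\Phi_{k+1}=(\frac12\Delta+\kappa)\Phi_k$. By (1), $\Delta$ preserves $\operatorname{span}(1,f,f^2)$, and $|f|\le1$. Hence $\Phi_k\le C^{k+1}$, with $C$ depending only on $\mu$ and $m_\pm$.

Geodesics are orbits of Killing fields, so the Taylor series of $u\circ\exp_p$ converges on all of $T_pM$. Thus every germ solving (1) extends to a ball whose radius is the injectivity radius of $M$. It therefore continues along every path, and extends to $M$ by the monodromy theorem. Germs constructed at nearby points of $L$ agree up to sign, so all of $L$ lies in one regular level.

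By [QW], $M_\pm=f^{-1}(\pm1)$ are submanifolds and the regular levels are tubes around them. By (1), their codimensions are $m_\pm+1\ge2$. Consequently all levels are connected.

**Step 3: a single weight.** We use the following standard facts (see [He]), with $2\rho=\sum d_\alpha\alpha$.

* $-\Delta$ acts on $V_\lambda$ by $\langle\lambda,\lambda+2\rho\rangle$.
* $V_\lambda V_{\lambda'}$ involves only weights $\preceq\lambda+\lambda'$.
* The $V_{\lambda+\lambda'}$-component of a product of two nonzero elements is their Cartan product, which is nonzero.

Write $u=\sum_{\lambda\in S}u_\lambda$ with all $u_\lambda\neq0$. The points $\lambda+\rho$, $\lambda\in S$, lie on one sphere. By (1), only the eigenvalues $0$, $\kappa$ and $2\kappa+2\mu^2$ can occur in $u^2$.

Fix $\lambda\in S$ and a generic $H\in\mathfrak a$ near $\lambda+\rho$. Then $\lambda$ uniquely maximizes $\langle\cdot,H\rangle$ on $S$, so $2\lambda$ occurs in $u^2$. Its eigenvalue is $2\kappa+2|\lambda|^2$. Hence every weight in $S$ has length $\mu$.

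Suppose $S\ne\{\lambda\}$, and let $\lambda'$ give the second largest value of $\langle\cdot,H\rangle$. The Cartan product of $u_\lambda$ and $u_{\lambda'}$ could be cancelled only by $u_\lambda^2$. That would require $\lambda'\prec\lambda$, which forces $|\lambda'+\rho|<|\lambda+\rho|$. So $\lambda+\lambda'$ occurs in $u^2$. But its eigenvalue $2\kappa+2\langle\lambda,\lambda'\rangle$ lies in $[2\kappa,2\kappa+2\mu^2)$, a contradiction. Thus $u\in V_\lambda$.

**Step 4: normal directions.** Let $N$ be a unit normal of a regular level, and let $T$ be a maximal flat tangent to $N$. On $T$ we have $f=\sum c_\sigma e^{i\sigma}$ with $|\sigma|\le\mu$. Equality holds only on the Weyl orbit of $\lambda$.

Along the normal geodesic, $f=\cos(\mu t+c)$. So $\mu N$ lies in that Weyl orbit, and $|c_{\pm\mu N}|=\frac12$. Averaging $f^2+\mu^{-2}|\nabla^Tf|^2\le1$ over $T$ gives
$$\sum|c_\sigma|^2(1+|\sigma|^2/\mu^2)\le1.$$
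Hence all other coefficients vanish. After conjugating, $N=\lambda/\mu$ and $f|_T=\cos(\lambda+c)$. In particular $\nabla f$ is tangent to $T$.

**Step 5: equation (2).** Let $\mathfrak z\subset\mathfrak a$ be the common kernel of the roots orthogonal to $\lambda$. The stabilizer of $\lambda$ in $K$ fixes $\mathfrak z$ pointwise. So each $H\in\mathfrak z$ defines a vector field $\hat H$ on the regular set, by $\hat H=g_*H$ wherever $N=g_*\lambda/\mu$.

Suppose $H\perp\lambda$. By Step 4, the flow of $\hat H$ is $p\mapsto\exp_p(t\hat H)$ and is defined for all $t$.

Let $W$ be the sum of the root spaces in $T_pM$ with $\alpha(N)>0$. On these spaces $B$ acts by $\alpha(N)$. Let $C$ act by $\alpha(H)$. For each $X$ there is $Z\in\mathfrak k$ with $\nabla_XN=[Z,N]$ and $\nabla_X\hat H=[Z,H]$. Thus $A$ preserves $W$, and the differential of the flow on $W$ is $\cos tC-\sin(tC)B^{-1}A$.

This map is invertible for all real $t$. With $A'=B^{-1/2}AB^{-1/2}$, this says that the unitary matrix
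$$e^{2itC}(1+iA')(1-iA')^{-1}$$
never has eigenvalue $-1$. A continuous argument of its determinant is then bounded, so $\operatorname{tr}C=0$.

The sum in (2) lies in $\mathfrak z$, and we have shown that it is orthogonal to $\mathfrak z\cap\lambda^\perp$. So it is a multiple of $\lambda$, and (4) gives the factor. ∎

*Proof of Corollary 3.* The right side of (2) takes finitely many values and $\lambda$ lies in a lattice. So there are finitely many triples $(\lambda,m_+,m_-)$. For each triple, the solutions of (1) in $\mathbb R\oplus V_\lambda$ form a real algebraic set, which has finitely many path components. Every value in $(-1,1)$ is regular for every solution. So the levels arising from one component are isotopic. ∎

## 3. Coupled polynomials

Let $M=S^n\times S^m$. Then $V_\lambda$ is a tensor product of spaces of spherical harmonics, of degrees $g$ and $g'$. If $gg'=0$, we are in case (a).

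Otherwise (2) gives
$$2(n-1)=g(m_++m_-),\qquad 2(m-1)=g'(m_++m_-).$$
With respect to the unit metrics, Theorem 2 also gives
$$|\nabla_xf|^2=g^2(1-f^2),\qquad\Delta_xf=-g(g+n-1)(f-c_0),$$
and likewise in $y$. So every slice satisfies (1) on its sphere, and is a CM polynomial by Münzner's theorem.

Thus $f$ is the restriction of a *coupled polynomial*: a form $F$ of bidegree $(g,g')$ whose slices $F(\cdot,y)$ and $F(x,\cdot)$, for unit $x,y$, are all CM polynomials with the same multiplicities. Conversely, the regular levels of a coupled polynomial are isoparametric for all radii.

There are finitely many orbits of CM polynomials in each dimension. By continuity, the slices $F_y=F(\cdot,y)$ lie in a single $SO(n+1)$-orbit.

The lengths of the two components of $\nabla f$ have constant ratio. So both components of every nonzero normal vector of $M_+$ are nonzero. Hence $M_+\to S^m$ and $M_+\to S^n$ are fibre bundles. Their fibres $Y\subset S^n$ and $Y'\subset S^m$ are connected and have codimension at least $2$.

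**Lemma 4.** *If a coupled polynomial exists and $n>m$, then $m\in\{2,4,8\}$ and $n=2m-1$.*

*Proof.* View $M_+\to S^n\times S^m$ as a map of bundles over $S^m$. Its homotopy fibre is that of the null-homotopic inclusion $Y\to S^n$. Doing the same over $S^n$ gives
$$Y\times\Omega S^n\simeq Y'\times\Omega S^m.\tag{5}$$

*Claim.* Let $2\le a<b$. If $\Omega S^a$ is a homotopy retract of $Z\times\Omega S^b$, where $Z$ is a complex of dimension at most $b-2$, then $a\in\{2,4,8\}$ and $b\le2a-1$.

The James model of $\Omega S^a$ has one cell in each dimension divisible by $a-1$, and zero cellular differential. Let $J$ be its $(b-2)$-skeleton. The composite $\Omega S^a\to Z\to\Omega S^a$ deforms to a map $r:\Omega S^a\to J$. Since $\Omega S^b$ is $(b-2)$-connected, $r|_J$ induces the identity on homology.

No nonzero class of even degree in $H^*(\Omega S^a;\mathbb Q)$ is nilpotent. So $J$ has no cell of positive even dimension. Hence $J=S^{a-1}$ and $b\le 2a-1$. Loop multiplication followed by $r$ is a map $J\times J\to J$ of bidegree $(1,1)$. The Hopf invariant one theorem [A1] now proves the claim.

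By (5), $m\in\{2,4,8\}$ and $n\le2m-1$. Then $\Omega S^m\simeq S^{m-1}\times\Omega S^{2m-1}$. If $n<2m-1$, the claim with $Z=Y'\times S^{m-1}$ makes $n$ a power of two as well. This is impossible. ∎

In Sections 4–6 we assume $n=m$, so that $g=g'$.

## 4. An obstruction from the tangent bundle

**Lemma 5.** *Let $\Sigma$ be the span of a Clifford system $P_0,\dots,P_k$ on $\mathbb R^{2l}$, with $l\ge2k\ge2$, and let $Q=\sum\langle P_iz,z\rangle^2$. A symmetric involution $\sigma$ satisfies*
$$\operatorname{tr}(\sigma\operatorname{Hess}Q)=8(l+1-k)\langle\sigma z,z\rangle$$
*if and only if either $\sigma\in\Sigma$, or $l=2k$ and $\sigma$ commutes with $\Sigma$. In particular, the identity component of the symmetry group of $Q$ preserves $\Sigma$.*

*Proof.* For symmetric $S$ we have $\operatorname{tr}(S\operatorname{Hess}Q)=8\langle T(S)z,z\rangle$, where
$$T(S)=\sum P_iSP_i+\tfrac12\sum\operatorname{tr}(SP_i)P_i.$$
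On $\Sigma$, $T$ is multiplication by $l+1-k$. On $\Sigma^\perp$ its eigenvalues are at most $k+1\le l+1-k$, and $k+1$ is attained exactly on the commutant of $\Sigma$.

Suppose $\sigma=P+C$ is an involution, with $0\ne P\in\Sigma$ and $C$ in the commutant. Then $2PC=I-P^2-C^2$ commutes with $\Sigma$. It also anticommutes with $\Sigma\cap P^\perp$. So $C=0$.

The last assertion follows because the unit sphere of $\Sigma$ is a connected component of the set of solutions $\sigma$. ∎

Let $F$ be coupled, with $n\ge5$ odd. Let $H$ be the identity component of the symmetry group of a slice $F_{y_0}$, and let $\tilde H$ be the simply connected cover of its semisimple part. A *compression* is a map $c:\tilde H\to SO(n)$ homotopic in $SO(n+1)$ to the given representation. Let $\tau\in\pi_{n-1}SO(n)$ classify $TS^n$.

**Lemma 6.** *For every compression $c$, there is $\beta\in\pi_{n-1}\tilde H$ with $c_*\beta=\tau$.*

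*Proof.* Let $\chi:(D^n,S^{n-1})\to(S^n,y_0)$ have degree one. Lift the family of slices to a map $a:(D^n,S^{n-1})\to(SO(n+1),H)$, so that $F_\chi=F_{y_0}\circ a^{-1}$. Let $Y$ be the fibre of $M_+$ over $y_0$. Take $x_0\in Y$ and identify $SO(n)$ with its stabilizer. Then $(ax_0,\chi)$ maps $(D^n,S^{n-1})$ to $(M_+,Y)$.

Since $\dim Y\le n-2$, the Wang sequences show that each projection induces an isomorphism $H^n(S^n)\to H^n(M_+)\cong H^n(M_+,Y)$. Therefore $ax_0:(D^n,S^{n-1})\to(S^n,Y)$ has degree $\pm1$.

Let $\beta$ be the class of $a|_{S^{n-1}}$ in $\pi_{n-1}H=\pi_{n-1}\tilde H$. This group is finite because $n-1$ is even. Attaching the compressing homotopy to $a$ as a collar gives a class in $\pi_n(SO(n+1),SO(n))=\pi_nS^n$ with boundary $c_*\beta$. The collar factors through $\tilde H\times[0,1]$, and $\beta$ vanishes in rational homology, so the collar contributes no degree. Hence $c_*\beta=\pm\tau$. ∎

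**Proposition 7.** *If $n$ is odd and $n\ne7$, then $g\le2$. If $n=9$ and $g=2$, the eigenspaces of a slice do not have dimensions $\{4,6\}$ or $\{5,5\}$.*

*Proof.* For $n=3$ there is nothing to prove. Let $r$ be the Radon–Hurwitz number of $n+1$. We use two facts.

* $\tau$ does not come from $SO(n-r)$, by Adams' theorem on vector fields [A2].
* $2\,\pi_{n-1}SO(n)=0$ for odd $n$, by Kervaire [Ke].

Recall also that $\operatorname{diag}(A,A')\simeq\operatorname{diag}(AA',I)$. So a representation of the form $V\oplus V$ has a compression with $c_*=0$. Compressions of the factors of $\tilde H$ can be multiplied pointwise, and their induced maps add. We contradict Lemma 6 in each case.

*The two cases with $g=2$.* Both groups compress into $SO(6)$, while $n-r=7$.

*FKM slices with $l\geq 2k$.* By Lemma 5, $H$ is locally the product of $Spin(k+1)$ and the centralizer of $\Sigma$. The centralizer acts equivalently on the two eigenspaces of $P_0$, so it contributes zero. The spin factor matters only for $k\ge2$. Write $\mathbb R^{2l}$ as a sum of $j$ irreducible Clifford modules of dimension $2\delta$. These are equivalent as $Spin(k+1)$-modules.

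If $j$ is even, the spin factor contributes zero. If $j\ge3$ is odd, it compresses into $SO(2\delta)$, which lies in $SO(n-r)$ because $r\le2\delta$.

If $j=1$, then $l=2^a$ with $a\ge5$, $k\le2a+2$ and $r\le2a+4$. So $r+1\le l-k$. Fix an orthonormal $(r+1)$-frame in the $+1$-eigenspace $E_+(P_0)$. An element $A\in Spin(k+1)$ carries it into $E_+(P)$, where $P=AP_0A^{-1}\in S^k$. The rank $l$ bundle $E_-(P)$ over $S^k$ has $l-k$ orthonormal sections, and we rotate the frame onto $r+1$ of them.

Thus the map $Spin(k+1)\to SO(n+1)/SO(n-r)$ factors, up to homotopy, through $S^k$. The target is $k$-connected, so the map is null-homotopic. Hence $Spin(k+1)$ compresses into $SO(n-r)$.

For the remaining cases we use the homotopy and cohomology of Lie groups as listed in [Mim].

*$Sp(2)$ and $G_2$.* Here $\pi_8Sp(2)=0$ and $\pi_{12}G_2=0$.

*$Sp(3)$, $n=13$.* By Bott periodicity, $\pi_{12}Sp(3)$ is generated by $\gamma\circ\eta$ with $\gamma\in\pi_{11}Sp(3)$. The map $\pi_{11}SO(11)\to\pi_{11}SO(13)$ is onto, since $w_{12}$ vanishes for bundles over $S^{12}$. So $c_*\beta$ comes from $SO(11)=SO(n-r)$.

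*$F_4$, $n=25$.* If $c_*\beta=\tau$, then $c$ extends to a map $Z=F_4\cup_\beta e^{25}\to SO(26)$ whose projection to $S^{25}$ has degree $\pm1$ on the new cell. Use mod $2$ cohomology. The primitive generators of $H^*(SO(26))$ satisfy $x_{25}=Sq^4x_{21}$, and $x_{25}$ is pulled back from $S^{25}$.

The ring $H^*(F_4)$ has generators in degrees $3,5,15,23$. So $H^{24}(F_4)$ is decomposable, $\beta^*$ kills it, and $x_{25}$ is nonzero on $Z$. On the other hand, a nonzero primitive class of odd degree is indecomposable. So $x_{21}$ vanishes on $F_4$, and hence on $Z$. This is a contradiction.

*$SU(5)\subset SU(10)$ and $Spin(10)\subset SU(16)$.* Put $(l,s)=(10,3)$ and $(16,5)$ respectively. The orbit of $x_0$ misses a point of $S^{2l-1}$, so we may choose $c$ with values in $SU(l-1)$. Since $\pi_{2l-2}SU(l)=0$, it extends to a map $Z=\tilde H\cup_\beta e^{2l-1}\to SU(l)$. Let $d$ be the degree of the new cell over $S^{2l-1}$. Then $d\tau=\tau$, so $d$ is odd.

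This map defines $\xi\in K^{-1}(Z)$, and $\operatorname{ch}_l\xi$ is $\pm d/(l-1)!$ times the class of the new cell. That class is rationally nonzero because $\beta$ is torsion. The primitive rational classes of $\tilde H$ have degrees $2j-1$ with $j<2s$. So $\operatorname{ch}_j\xi=0$ for $j\ge2s$, $j\ne l$.

Consider the combination of Adams operations
$$\Psi=\sum_{0<|i|\le s}(-1)^{s-i}\binom{2s}{s+i}\psi^i.$$
It multiplies $\operatorname{ch}_j$ by $N_j=\sum(-1)^{s-i}\binom{2s}{s+i}i^j$, which vanishes for $1\le j<2s$. Since $K^*(\tilde H)$ is torsion-free [Ho], $\Psi\xi$ vanishes on $\tilde H$. It therefore comes from the sphere $Z/\tilde H$, and Bott integrality gives $(l-1)!\mid dN_l$.

In the two cases, $N_{10}=6!\cdot147$ and $N_{16}=10!\cdot61490$. Their $2$-adic valuations are $4$ and $9$, while those of $9!$ and $15!$ are $7$ and $11$. So $d$ is even, a contradiction. ∎

## 5. Degrees one and two

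If $g=1$, then $F=\langle Ax,y\rangle$ with $A$ orthogonal, which is case (b).

**Proposition 8.** *If $g=2$ and $n\ne4$, then $F$ defines a family of type (b) or (d).*

*Proof.* Put $l=n+1$. Choose the sign of $F$ so that $k=m_++1\le l/2$. Let $b=\frac12(|x|^2|y|^2-F)$. Each slice of $b$ is the quadratic form of an orthogonal projection of rank $k$.

For $z=(x,y)\in\mathbb R^{2l}$, set $Q=(|x|^2-|y|^2)^2+4b$. Direct computation gives
$$|\nabla Q|^2=16|z|^2Q,\qquad\Delta Q=8(k+1)|z|^2,$$
$$(\Delta_x-\Delta_y)Q=8(l+1-k)(|x|^2-|y|^2).$$
So $|z|^4-2Q$ is a CM quartic with multiplicities $(k,l-k-1)$. The pair $\{2,2\}$ requires $n=4$, and $\{4,5\}$ is excluded by Proposition 7. Hence $Q$ or $|z|^4-Q$ equals $\sum\langle P_iz,z\rangle^2$ for some Clifford system.

If $|z|^4-Q$ does, each $\langle P_iz,z\rangle$ vanishes on both summands $\mathbb R^l$. It thus has the form $2\langle E_ix,y\rangle$, and we obtain (b).

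If $Q$ does, apply Lemma 5 to $\sigma=\operatorname{diag}(I,-I)$. When $\sigma\in\Sigma$, we may take $P_0=\sigma$, and the other $P_i$ give (b). Otherwise $l=2k$ and the system preserves both summands, defining Hopf maps $\pi'$ and $\pi''$. Then $Q=|\pi'(x)+\pi''(y)|^2$, so $F$ is equivalent to $\pm\langle\pi(x),\pi(y)\rangle$.

For $k=8$ this is (d). For $k=2,4$ and unit $x,y$, we have $\langle\pi(x),\pi(y)\rangle=2|(x,y)|^2-1$, where $(x,y)$ is the complex or quaternionic Hermitian product. This is of type (b). ∎

Family (d) is not of type (b). Otherwise the nonzero skew matrix $E_1^TE_2$ would preserve every octonionic line. It would then commute with a Clifford system that generates $M_{16}(\mathbb R)$.

## 6. The case $S^7\times S^7$

**Lemma 9.** *Let $h_0,\dots,h_k$, $k\ge1$, be real biquadratic forms on $\mathbb R^8\times\mathbb R^8$. Suppose they are the forms of a Clifford system in $x$ for each unit $y$, and in $y$ for each unit $x$. Then, after orthogonal changes of $x$ and $y$, we have $h_i=\langle P_i(xy),xy\rangle$ with constant matrices $P_i$.*

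*Proof.* The form $h_0$ is coupled, with eigenspaces of dimension $4$. By Proposition 8 it is of type (b) with four matrices $E_i$. Normalize $E_1=I$. Up to equivalence and signs, there are two triples of anticommuting complex structures on $\mathbb R^8$: the quaternionic one, and multiplication by three imaginary octonion units.

In the first case, the eigenbundles of $h_0(\cdot,y)$ over $S^7$ are $y\mathbb H$ and $(y\mathbb H)^\perp$. The former is trivial. The latter is not: it is associated with $Sp(2)\to S^7$, whose characteristic class generates $\pi_6S^3\subset\pi_6SO(4)$. But $h_1$ gives an isomorphism between them, a contradiction.

So we may assume $h_0=\langle P_0(xy),xy\rangle$. For unit $y$, write $h_i=\langle P_i(y)(xy),xy\rangle$. For $i\geq1$, the matrix $P_i(y)$ is polynomial in $y$ and anticommutes with $P_0$. Its off-diagonal block is a polynomial map $S^7\to O(4)$. Every polynomial map $S^4\to S^3$ is constant by Wood's theorem [Wo], so $P_i(y)$ is constant. ∎

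**Proposition 10.** *If $n=7$ and $g\ge3$, then $F(x,y)=F_0(xy)$ for a CM polynomial $F_0$, after orthogonal changes of $x$ and $y$.*

*Proof.* Put $q=\sum y_i^2$ and $\mathbb S=\{q=1\}\subset\mathbb C^8$. The $SO(8,\mathbb C)$-orbit of a real polynomial is closed, and its stabilizer is the complexification of its stabilizer in $SO(8)$ [Bi]. Since $S^7$ is Zariski dense in $\mathbb S$, all the $F_y$ with $y\in\mathbb S$ lie in one complex orbit.

### Degree four

Choose the sign of $F$ so that $m_+=1$, and put $b=\frac12(|x|^4q^2-F)$. Each real slice of $b$ has the form $h'\bar h'$, where $h'=\langle(P_0+iP_1)\,\cdot\,,\cdot\rangle$ has nilpotent matrix of rank $4$.

For every $y\in\mathbb S$, the polynomial $b(\cdot,y)$ is therefore a product of two nonproportional irreducible quadrics. These factors define an unramified double cover of $\mathbb S$, which splits because $\mathbb S$ is simply connected. The ring $\mathbb C[\mathbb S]$ is factorial and its units are constants. Gauss's lemma gives $b=h\bar h$, with $h\in\mathbb C[\mathbb S][x]$ quadratic in $x$.

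Fix a real unit $x$ and write $b(x,\cdot)=h'\bar h'$. Every form $h'-cq$ has rank at least $4$, so $h'$ is irreducible in $\mathbb C[\mathbb S]$. Hence $h(x,\cdot)$ is a unimodular multiple of $h'$ or $\bar h'$. Thus $h$ is biquadratic, and Lemma 9 applies to its real and imaginary parts.

### Degrees three and six

Put $e=g/3$. A *model* is a map $X^0$ on $\mathbb R^8$, normalized by $\operatorname{tr}X^0(x)^2=6|x|^{2e}$, of the following kind:

* for $e=1$, a linear isomorphism onto the traceless Hermitian $3\times3$ matrices;
* for $e=2$, a Hopf map to the traceless real symmetric $3\times3$ matrices.

Every real slice of $F$ is $\frac12\det X^0$ for some model. We will assemble the models into one matrix of bidegree $(e,e)$.

**Step 1: a rational matrix.** Fix a model $X^0$ of one slice. The stabilizer of $\det X^0$ in $SO(8)$ is $PSU(3)$ for $e=1$ (transposition has determinant $-1$) and $SO(4)$ for $e=2$. Its complexification acts on $X^0$ by conjugation through $\Gamma=PGL_3(\mathbb C)$, respectively $\Gamma=SO_3(\mathbb C)\cong PGL_2(\mathbb C)$.

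For $y\in\mathbb S$, consider the maps $X^0\circ A$, $A\in SO(8,\mathbb C)$, with determinant $2F_y$. They form one free $\Gamma$-orbit $\mathcal P_y$, and $\mathcal P_{-y}=(-1)^e\mathcal P_y$. Setting $\mathcal P_{ty}=t^e\mathcal P_y$ gives a $\Gamma$-torsor over $U=\mathbb P^7\setminus\{q=0\}$.

Since $U\simeq\mathbb{RP}^7$, we have $H^2(U;\mathbb Q)=H^3(U;\mathbb Z)=0$, so the Brauer group of $U$ vanishes. The torsor thus has a rational section $X(x,y)$. It is a form of degree $e$ in $x$, whose coefficient matrices are rational and homogeneous of degree $e$ in $y$. It is symmetric if $e=2$, and
$$\det(t-X)=t^3-3|x|^{2e}q^e\,t-2F(x,y).\tag{6}$$

**Step 2: the invariants have no poles.** The $\Gamma$-invariants of the coefficient matrices are regular where $q\ne0$. Suppose one has a pole along $q=0$.

We apply semistable replacement [Mu, Lemma 5.3]. After extending the valued field, there are $\gamma\in\Gamma$ and a rational $N>0$ such that $q^N\gamma X\gamma^{-1}$ is integral and has $\Gamma$-semistable reduction $\bar X$. By (6), $\bar X(x)$ is nilpotent for all $x$.

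Let $e=2$. Identify traceless symmetric matrices with binary quartics, so that nilpotent means having a root of multiplicity at least three. Gauss's lemma gives $\bar X=\ell^3\ell'$, with $\ell,\ell'$ polynomial in $x$. Since $\bar X$ is quadratic in $x$, the factor $\ell$ is independent of $x$. So $\bar X$ is unstable, a contradiction.

Let $e=1$. The image of $\bar X$ is a linear space of nilpotent matrices, and by semistability it is not triangularizable. If all its elements had square zero, they would anticommute and generate a nilpotent algebra. So we may assume it contains $a=E_{12}+E_{23}$.

Every $b$ in the space satisfies $\operatorname{tr}a^2b=\operatorname{tr}ab=0$. That is, $b_{31}=0$ and $b_{32}=-b_{21}$. Since the space is not triangular, some $b$ has $b_{21}=1$. Then $\operatorname{tr}a^2b^2=-1$ and $\det[a,b]=-2$.

It follows that $\operatorname{tr}\big(X(x)^2X(x')^2\big)$ and $\det[X(x),X(x')]$ have poles of orders exactly $4N$ and $6N$. Both orders are integers, so $4N\ge2$. However, expanding in the orthogonal basis formed by $I$ and the eight coefficient matrices gives
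$$\operatorname{tr}\big(X(x)^2X(x')^2\big)=12q^2|x|^2|x'|^2+\frac{2}{3q}\langle\nabla F_y(x),\nabla F_y(x')\rangle.$$
This has at most a simple pole, a contradiction.

**Step 3: a lattice.** Let $R=\mathbb C[y]$, with fraction field $\mathbb K$. Let $\mathcal R$ be the $R$-algebra generated by the coefficient matrices. It spans $M_3(\mathbb K)$, and by Step 2 its traces lie in $R$. So it is finite over $R$. Hence
$$\Lambda=(\mathcal R\cdot R^3)^{**}\subset\mathbb K^3$$
is a graded, reflexive, $\mathcal R$-stable lattice.

Over $q\ne0$, $\mathcal R$ is the Azumaya algebra of the torsor. There $\Lambda$ is locally free and its fibres are irreducible $\mathcal R$-modules.

The fibre at the generic point of $q=0$ is irreducible too. Otherwise, by (6), $2F(x,\cdot)$ would be a cube in the function field of that quadric for every real unit $x$. But $dq$ and $dF(x,\cdot)$ are independent on a dense subset of their common zero set. This is the Kostant–Rallis theorem [KR] for the isotropy representations of the symmetric spaces $SU(3)$ and $G_2/SO(4)$.

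So the reduction of $\Lambda$ at every height one prime is irreducible. By Nakayama's lemma and factoriality of $R$:

$(*)$ *Any two reflexive $\mathcal R$-stable lattices differ by a scalar.*

**Step 4: the lattice is free.** Fix a real unit $x_0$ and a model $X'(y)$ of the slice $F(x_0,\cdot)$. Put $\mathcal B=R[t]/\det(t-X')$.

Over $q\ne0$, the map $(t,y)\mapsto t-X'(y)$ is a submersion to all matrices ($e=1$) or all symmetric matrices ($e=2$). So there $\operatorname{Spec}\mathcal B$ is singular exactly where $t-X'$ has rank one. Over $q=0$, the singular points have codimension at least $3$, by the independence of differentials just used. Thus $\mathcal B$ is a normal graded domain.

Let $t$ act on $\Lambda$ by $X(x_0,\cdot)$, and on $\Lambda'=R^3$ by $X'$. Both become reflexive $\mathcal B$-modules of rank one.

Over $q\ne0$, the singular locus consists of the cones over the complexified focal orbits, so its real points are Zariski dense. At those points $X(x_0,y)$ is diagonalizable, so $t-X(x_0,y)$ has rank one. Hence $\Lambda$, like $\Lambda'$, needs exactly two generators at each generic point of this locus.

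If $e=1$, then $\mathcal B$ is the ring of the generic $3\times3$ determinant. Its class group is $\mathbb Z$, generated by $\Lambda'$, and transposing $X'$ gives the inverse class [BV]. At the generic singular point, which has local equation $uv=wz$, the class $j$ needs $|j|+1$ generators. So $\Lambda\cong\Lambda'$, after transposing $X'$ if necessary.

If $e=2$, the singularities in codimension two have local equation $uv=w^2$ and local class group $\mathbb Z/2$. Both modules are nonfree there. So $[\Lambda]-[\Lambda']$ is a line bundle outside a set of codimension at least $3$.

Both modules are also self-dual. This follows from the symmetry of $X$ and $X'$, from $(*)$, and from $\operatorname{Hom}_{\mathcal B}(-,\mathcal B)\cong\operatorname{Hom}_R(-,R)$. So the line bundle has order at most two and defines an étale double cover. By purity for complete intersections [SGA2, X.3.4], étale covers extend across sets of codimension at least $3$. Since $\operatorname{Spec}\mathcal B$ is a contractible cone, the cover is trivial. Again $\Lambda\cong\Lambda'$.

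In both cases the isomorphism can be chosen homogeneous. In the resulting basis, $X$ is a polynomial matrix of bidegree $(e,e)$ with $X(x_0,\cdot)=X'$. The same argument at any other real unit $x$ shows that $X(x,\cdot)$ is conjugate to a model by a constant matrix.

**Step 5: reality.** Let $X^\dagger(x,y)=\overline{X(\bar x,\bar y)}^{\,T}$. For real unit $y$, the map $X(\cdot,y)$ is conjugate to a model. So corresponding words in the coefficients of $X$ and $X^\dagger$ have the same traces. By absolute irreducibility and $(*)$, $X^\dagger=\gamma X\gamma^{-1}$ for some $\gamma\in GL_3(R)$.

Setting $x=x_0$ shows that $\gamma$ is a $\mathcal B$-automorphism of $\Lambda'$. It is therefore a unit of $\mathcal B$, hence a constant. So $X^\dagger=X$. For $e=2$, the same argument gives $X^T=X$.

If $e=1$, then $X$ is a real bilinear map into an $8$-dimensional Euclidean space with $\operatorname{tr}X^2=6|x|^2|y|^2$. By Hurwitz's theorem it is octonion multiplication, up to isometries and scale.

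If $e=2$, each real slice of $X$ is real symmetric and conjugate to a model, hence orthogonally conjugate to one. So it is a Hopf map, and Lemma 9 applies to its five components.

In both cases $F=\frac12\det X$ has the required form. ∎

**Lemma 11.** *If $F_0$ is a CM polynomial of degree $4$ or $6$ on $\mathbb R^8$, then $F_0(xy)$ is not invariant under any nontrivial one-parameter group of rotations of $y$.*

*Proof.* Suppose $W\ne0$ generates such a group, and let $L_x$ be left multiplication by a unit octonion $x$. Then every $L_xWL_x^{-1}$ lies in the symmetry algebra of $F_0$, which has dimension at most $7$.

The map $L_x$ is Clifford multiplication between the half-spin spaces of $\mathbb R^8$. Identify both of their orthogonal algebras with $\mathfrak{so}(8)$. Conjugation by $L_x$ then becomes conjugation by the reflection $I-2xx^T$, which sends $W$ to $W-2(xx^TW+Wxx^T)$.

So the span of these elements contains $SW+WS$ for every traceless symmetric $S$. Let $w_1,\dots,w_4$ be the rotation numbers of $W$. Each nonzero number $w_i\pm w_j$ with $i<j$ contributes two dimensions to this span, and at least six of these numbers are nonzero. The span has dimension at least $12$, a contradiction. ∎

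## 7. Proof of Theorem 1

The families (b)–(e) are defined by coupled polynomials. In (b), after an affine normalization, the slices are unit linear forms or forms of involutions. For (c)–(e), note that Hopf pullback and multiplication by a unit octonion take CM polynomials to CM polynomials with the same multiplicities. So all the listed hypersurfaces are isoparametric for all radii.

Conversely, by Section 3, an isoparametric hypersurface not of type (a) lies in a regular level of a coupled polynomial $F$.

*Suppose $n=m$.* Degree $1$ gives (b). If $n=4$ and $g>1$, then $F(\pi(x),\pi(y))$ is coupled on $S^7\times S^7$ and has degree $4$ or $6$. It is invariant under the Hopf action on $y$, which contradicts Proposition 10 and Lemma 11.

Now let $n\ne4$. Degree $2$ gives (b) or (d) by Proposition 8. If $g\ge3$, then $n$ is odd by the classification in spheres. So $n=7$ by Proposition 7, and Proposition 10 gives (e).

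*Suppose $n>m$.* By Lemma 4, $n=2m-1$ with $m\in\{2,4,8\}$, and so $g=2g'$. If $g'>1$, then $F(x,\pi(y))$ is coupled on $S^n\times S^n$ and has degree at least $4$. Proposition 7 forces $n=7$, and Proposition 10 and Lemma 11 again give a contradiction.

Hence $g'=1$ and $F=\sum_{i=0}^m y_i\langle P_ix,x\rangle$, where $\sum y_iP_i$ is an involution for every unit $y$. The $P_i$ form a Clifford system on $\mathbb R^{2m}$, so they define a Hopf map. This is (c). ∎
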